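\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathsf M}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\title{Undecidable large deviations for linear spectral statistics\\
of large random covariance matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
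Let $\Sigma_n=n^{-1/2}X_n$, where $X_n$ is an $n\times n$ matrix with
i.i.d.\ standardized entries. The limit and the Gaussian fluctuations of
the linear statistics $\tr f(\Sigma_n\Sigma_n^T)$ are given by explicit
formulas. We prove that their large deviations admit no such description
in general. We construct one computable, compactly supported and absolutely
continuous entry distribution, with the first five moments of a standard
Gaussian, for which no algorithm approximates the asymptotic value of
\[
\frac1{n^2}\log\E\exp\bigl(-n\tr p(\Sigma_n\Sigma_n^T)\bigr)
\]
as a function of the polynomial $p$. The tail exponents of
$\tr p(\Sigma_n\Sigma_n^T)$ are uncomputable as well. Moreover, the
empirical spectral measure does not satisfy, along any subsequence, a large
deviation principle whose rate function can be computably approximated from
below. The same results hold for Wigner matrices.

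The proof rests on a scaling theorem. It shows that a small value of the
mutual information $\log\det(I+\rho\Sigma_n\Sigma_n^T)$ can force
identically distributed entries to arrange themselves into a block pattern.
In this pattern we encode the nonlocal games of the theorem
$\mathrm{MIP}^*=\mathrm{RE}$.
\end{abstract}

\tableofcontents

\section{Introduction}

A linear statistic of the eigenvalues of a random matrix raises the same
three questions as a sum of independent variables: its limit, its
fluctuations and its large deviations. For covariance matrices with i.i.d.\
entries, the first was settled by Mar\v cenko and Pastur \cite{MP}. The
second was settled by Bai and Silverstein \cite{BS} and, for general entries
and nonanalytic test functions, by Najim and Yao \cite{NY}; see also
\cite{LP,Sh,LS}. This article concerns the third. We show that, in contrast
with Cram\'er's theorem, it has no computable answer, even for bounded
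entries and an identity population covariance.

\subsection*{The model}
Let $\nu$ be a probability distribution on $\R$ with mean $0$ and variance
$1$, and let
\[
\Sigma_n=\frac1{\sqrt n}X_n,
\]
where $X_n$ is an $n\times n$ matrix whose entries have law $\nu$. In the
\emph{covariance model} the entries are independent, and we put $\omega=1$.
This is the model of \cite{NY} with $N=n$ and $R_n=I$. In the \emph{Wigner
model} $X_n$ is symmetric, its entries on and above the diagonal are
independent, and we put $\omega=1/2$. We study
\begin{equation}\label{eq:FH}
F_n(f)=\frac1{\omega n^2}\log\E\,e^{-\omega n\tr f(\Sigma_n\Sigma_n^T)},
\qquad
H_n(f)=\frac1{\omega n^2}\log\PP\bigl(\tr f(\Sigma_n\Sigma_n^T)\le0\bigr).
\end{equation}
By Markov's inequality, $H_n(f)\le F_n(f)$. The quantity $F_n(f)$ is the
free energy of a one-matrix model with a product reference measure.

For Gaussian entries, Ben Arous and Guionnet \cite{BG} and Hiai and Petz
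\cite{HP} proved a large deviation principle (LDP) at speed $n^2$ for the
empirical spectral measure. Its rate function is a logarithmic energy, and
the limit of $F_n(f)$ is the value of an equilibrium problem.

\subsection*{Non-Gaussian entries}
For bounded entries, the concentration inequalities of Guionnet and Zeitouni
\cite{GZ} give upper bounds at the same speed $n^2$. Identifying the rate is
a long-standing problem; we refer to Guionnet's survey \cite{Gui}.

Rate functions have been found when the deviation has a simpler cause. This
is the case for entries with tails heavier than Gaussian (Bordenave and
Caputo \cite{BC}, Groux \cite{Gr}) and for the largest eigenvalue (Guionnet
and Husson \cite{GH}). It is also the case for eigenvalues of $X_n$ of order
$n$ (Chatterjee and Varadhan \cite{CV}), which is the scale of a question
posed by Najim \cite{Na} at Dembo's suggestion. For the bulk of the
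spectrum, a rate function for small perturbations of the Gaussian law is
conjectured in \cite{Formal}.

We construct one explicit law $\nu$ for which the asymptotics of
\eqref{eq:FH}, over polynomials $f$, encode the halting problem
(Theorem~\ref{th:main}). No computable formula can therefore give the rate
function (Theorem~\ref{th:rate}). The fourth cumulant of $\nu$ vanishes, so
the central limit theorem of \cite{NY} does not distinguish $\nu$ from the
Gaussian law.

\subsection*{From several matrices to one}
The source of undecidability is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of
Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY}. We use it as a black
box. It concerns families of noncommuting matrices, and it refutes Connes'
embedding conjecture. For several matrices, this already obstructs the
natural candidate rate function; see \cite{OAI,Je} for further recent
counterexamples.

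Here there is a single matrix, its entries are identically distributed, and
only its spectrum is observed. The model singles out no block, so the
structure which carries the noncommuting family has to be created by the
deviation itself.

\subsection*{Mutual information and block patterns}
We take for $\nu$ a mixture of narrow uniform laws. A component has a center
$y$, a width $e^{-Lw}$ and a weight close to $e^{-\Lambda(w-1)}$, where
$1\ll\Lambda\ll L$. Choosing a component for each entry defines an array
$(w_{ij})$, and the weights favor a small average of this array.

Our statistic contains the mutual information
$\log\det(I+\rho\Sigma_n\Sigma_n^T)$ at a very large $\rho$. For a given
average of $(w_{ij})$, this term is smallest when $w_{ij}$ has the form
$u_i+v_j$. Theorem~\ref{th:scaling} proves this outside an event of
probability $e^{-An^2}$, with $A$ arbitrarily large. The numbers $u_i$ and
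$v_j$ then act as labels of the rows and columns. We allow a nonzero center
only for certain values of $w$, so the matrix of centers inherits a pattern
of zero blocks. The rest of the statistic rewards a list of singular values
which is compatible with this pattern only if a given nonlocal game has a
good quantum strategy.

\section{General background---games and log-determinants}

\subsection{Notation}
The singular values of a matrix $B$ are $s_1(B)\ge s_2(B)\ge\cdots$,
completed by zeros. The eigenvalues of a symmetric matrix are
$\lambda_1\ge\lambda_2\ge\cdots$. The operator, Hilbert--Schmidt and trace
norms are $\|B\|$, $\|B\|_2$ and $\|B\|_1$. A bar denotes the average of the
entries of a vector or of an array. We use the inequalities of Mirsky,
Lidskii and Fan--Hoffman \cite{Bh}:
\begin{gather*}
\sum_k\bigl(s_k(B)-s_k(B')\bigr)^2\le\|B-B'\|_2^2,\qquad
\sum_k|\lambda_k(S)-\lambda_k(S')|\le\|S-S'\|_1,\\
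\lambda_k\bigl((B+B^T)/2\bigr)\le s_k(B).
\end{gather*}

\subsection{Nonlocal games}
A \emph{game} will mean the following data:
\begin{itemize}
\item integers $m\ge K\ge2$;
\item a nondecreasing surjection $x:\{1,\dots,m\}\to\{1,\dots,K\}$;
\item a set of pairs $\{a,b\}$ with $x(a)\ne x(b)$, called \emph{conflicts}.
\end{itemize}
One thinks of $a$ as an answer to the question $x(a)$. We call $a$ and $b$
\emph{compatible} if $x(a)\ne x(b)$ and $\{a,b\}$ is not a conflict. A
\emph{strategy} of dimension $d\ge1$ is a family of real positive
semidefinite $d\times d$ matrices $(A_a)$ such that
$\sum_{a:x(a)=x}A_a=I$ for every $x$.

\begin{prop}[\cite{JNVWY}]\label{prop:mip}
An algorithm associates a game with each Turing machine $\M$ in such a way
that:
\begin{enumerate}
\item If $\M$ halts, there is a strategy $(P_a)$ made of orthogonal
projections, with $P_aP_b=0$ for every conflict $\{a,b\}$.
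\item If $\M$ does not halt, every strategy of dimension $d$ satisfies
$\sum_{\{a,b\}\ \mathrm{conflict}}\tr A_aA_b\ge d/2$.
\end{enumerate}
\end{prop}

This restates the main result of \cite[Section 12]{JNVWY}; see also
\cite{BCV}. That result provides a two-player game which has a perfect
finite-dimensional projective and consistent strategy if $\M$ halts, and
entangled value at most $1/2$ otherwise. Take as questions the disjoint
union of the questions of the two players. Take as conflicts the rejected
pairs of answers to pairs of questions of positive probability.

A perfect consistent strategy can be taken projective on a maximally
entangled state \cite[Lemma 3.2]{MRV}. Doubling the dimension makes it real,
which gives the first assertion. Conversely, a strategy in our sense, played
on a maximally entangled state, loses with probability at most
$d^{-1}\sum\tr A_aA_b$. This gives the second assertion.

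\subsection{Log-determinants under diagonal scaling}
For a real $n\times n$ matrix $B$ and $u,v\in\R^n$, let
\[
B^{u,v}=\bigl(e^{u_i+v_j}B_{ij}\bigr),\qquad
\Psi(B)=\frac12\log\det(I+BB^T),\qquad
\Pi_d(B)=\sum_{k\le d}\log s_k(B).
\]

\begin{lemma}\label{lem:psi}
\begin{enumerate}
\item[(i)] The map $(u,v)\mapsto\Psi(B^{u,v})$ is convex. Its derivative in
$u_i$ is $1-[(I+B^{u,v}(B^{u,v})^T)^{-1}]_{ii}$, and the transposed formula
gives its derivative in $v_j$.
\item[(ii)] If $u_i+v_j\ge0$ for all $i,j$, then
$\Psi(B^{u,v})\le\Psi(B)+\sum_iu_i+\sum_jv_j$.
\item[(iii)] If $\|B'\|_2^2\le n$, then $\Psi(B+B')\le\Psi(B)+2n$.
\item[(iv)] If $d\le\operatorname{rank}B$, then $\Pi_d(B)\le\Psi(B)$, and
$\tau\mapsto\Pi_d(B^{\tau u,\tau v})$ is convex on $\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula,
\[
e^{2\Psi(B^{u,v})}=\sum_{|\I|=|\J|}
\exp\Bigl(2\sum_{i\in\I}u_i+2\sum_{j\in\J}v_j\Bigr)(\det B_{\I\J})^2.
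\]
This gives the convexity in (i), and the derivative is a direct computation.
It also gives (ii), because $\I^c$ and $\J^c$ have the same size.

For (iii), the sum $\sum_k\log(1+s_k(B))$ lies between $\Psi(B)$ and
$\Psi(B)+n$. It is at most $\sqrt n\|B\|_2$, and it is subadditive by
Rotfel'd's inequality \cite{Bh}.

The inequality in (iv) is clear. We have
$\Pi_d(B^{\tau u,\tau v})=\log\|e^{\tau D_1}(\wedge^dB)e^{\tau D_2}\|$ with
$D_1,D_2$ real and diagonal. For complex $\tau$, this norm depends only on
$\operatorname{Re}\tau$. Convexity follows from the three lines theorem.
\end{proof}

\section{Statement of the results}

\subsection{Large deviations of linear spectral statistics}
An absolutely continuous law is called \emph{computable} if an algorithm,
given $k$, returns a step function with rational data at $L^1$ distance at
most $2^{-k}$ from its density.

\begin{theorem}\label{th:main}
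There is a computable, symmetric, absolutely continuous law $\nu$ on
$[-4,4]$, with $\int x^2d\nu=1$ and $\int x^4d\nu=3$, which has the following
property. An algorithm associates with each Turing machine $\M$ a polynomial
$p\in\mathbb Q[\lambda]$, bounded below on $\R_+$, and a rational number $J$
such that, in both the covariance model and the Wigner model:
\begin{enumerate}
\item If $\M$ halts, then
\begin{equation}\label{eq:yes}
\liminf_{n\to\infty}F_n(p)\ge\liminf_{n\to\infty}H_n(p)\ge-J.
\end{equation}
\item If $\M$ does not halt, then
\begin{equation}\label{eq:no}
\limsup_{n\to\infty}H_n(p)\le\limsup_{n\to\infty}F_n(p)\le-J-1.
\end{equation}
\end{enumerate}
\end{theorem}

Theorem~\ref{th:main} is proved in Section~\ref{sec:main}.

\begin{coro}
For this law $\nu$, and in either model:
\begin{enumerate}
\item No algorithm, given $p\in\mathbb Q[\lambda]$ bounded below on $\R_+$,
returns a number within $1/3$ of the interval
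$[\liminf F_n(p),\limsup F_n(p)]$.
\item If the axioms ZFC of set theory are consistent, there is an explicit
pair $(p,J)$ for which \eqref{eq:no} is true but not provable in ZFC.
\end{enumerate}
\end{coro}

\begin{proof}
Comparing the output of such an algorithm with $-J-1/2$ would decide the
halting problem. For the second assertion, let $\M$ search for a
contradiction in ZFC. A proof of \eqref{eq:no} would show that $\M$ does not
halt, against G\"odel's second incompleteness theorem.
\end{proof}

\subsection{The rate function of the spectral measure}
The empirical spectral measure of $\Sigma_n\Sigma_n^T$ belongs to the set
$\mathcal K$ of probability measures on $\R_+$ with mean at most $16$. This
set is compact for the bounded Lipschitz metric. Hence an LDP at speed
$\omega n^2$ holds along some subsequence \cite[Lemma 4.1.23]{DZ}.

Call a function $\mathcal R$ on $\mathcal K$ \emph{lower semicomputable} if
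$\mathcal R=\sup_k\mathcal R_k$, where an algorithm, given $k$, returns a
Lipschitz constant of $\mathcal R_k$ and evaluates $\mathcal R_k$ to any
accuracy at finitely supported measures with rational data. The Gaussian
rate functions have this property, as one sees by truncating their kernels.

\begin{theorem}\label{th:rate}
Let $\nu$ be as in Theorem~\ref{th:main}. In either model, suppose that the
empirical spectral measure of $\Sigma_n\Sigma_n^T$ satisfies an LDP at speed
$\omega n^2$ along a subsequence. Then its rate function is not lower
semicomputable.
\end{theorem}

Theorem~\ref{th:rate} is proved in Section~\ref{sec:rate}.

\begin{rem}
The law $\nu$ is built for the purpose, and its density is unbounded. The
theorems exclude a computable formula valid for all bounded entries. They do
not exclude one for a particular law, such as the Rademacher law, or for
small deviations. They make no assertion about the convergence of $F_n(p)$,
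and we treat only square matrices.
\end{rem}

\subsection{A scaling theorem for the mutual information}
The main probabilistic step holds for independent entries with arbitrary
centers.

\begin{theorem}\label{th:scaling}
Let $t,D,A$ be positive integers and let $\eps\in(0,1)$ be rational. One can
compute $L_0$ such that the following holds for every integer $L\ge L_0$ and
every $n\ge n_0(t,D,A,\eps,L)$.

Let $X$ be a real $n\times n$ matrix with independent entries, or a
symmetric matrix with independent entries on and above the diagonal. Let
$w_{ij}\in[0,2t]$ be deterministic, and symmetric in the second case. Assume
that $X_{ij}$ has a density bounded by $De^{Lw_{ij}}$ whenever $w_{ij}<2t$.
Put $\Sigma=X/\sqrt n$. Then, with probability at least $1-e^{-An^2}$, there
exist $u,v\in[-t,t]^n$ such that
\begin{gather}
\#\{(i,j):u_i+v_j>w_{ij}+\eps\}\le\eps n^2,\label{eq:sc1}\\
\frac1{nL}\Psi(e^{Lt}\Sigma)-t\ \ge\
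\frac1{nL}\Psi(\Sigma^{Lu,Lv})-\bar u-\bar v-\eps.\label{eq:sc2}
\end{gather}
\end{theorem}

\section{Proof of Theorem~\ref{th:scaling} (scaling)}

We choose $(u,v)$ by convex minimization, as in the scaling theorems of
Barthe \cite{Ba} and Forster \cite{Fo}. The scaled matrix then has an
approximate kernel which is spread over the relevant coordinates. The next
lemma shows that this is very unlikely if many entries are widely dispersed.

\subsection{A small ball estimate}

\begin{lemma}\label{lem:ball}
Given rational $\eps,\gamma\in(0,1)$ and $A>0$, one can compute $\rho>0$ such
that the following holds for large $N$. Let $H$ be a real symmetric
$N\times N$ matrix with independent entries on and above the diagonal. Let
$\B$ be a set of at least $\eps N^2$ pairs $\{i,j\}$, $i\ne j$, for which
$H_{ij}$ has a density bounded by $\rho\sqrt N$. Put $Q=(I+H^2)^{-1}$. Then
\[
\PP\bigl(Q_{ii}\ge\gamma\text{ for every $i$ belonging to a pair of }\B\bigr)
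\le e^{-AN^2}.
\]
\end{lemma}

\begin{proof}
Let $\eps'=\gamma^2\eps/8$ and $b=18^{1/\eps'}$, and assume that the event
occurs.

\emph{Choice of a block.} Since $0\le Q\le I$, there is a random subset
$\mathcal X$ of $\{1,\dots,N\}$ with $\PP(\I\subset\mathcal X)=\det Q_{\I\I}$
for all $\I$ \cite{Ly}. The mean number of pairs of $\B$ contained in
$\mathcal X$ is
\[
\sum_{\{i,j\}\in\B}(Q_{ii}Q_{jj}-Q_{ij}^2)\ge8\eps'N^2-N.
\]
The values of $\mathcal X$ of probability less than $3^{-N}$ contribute at
most $N^2(2/3)^N$ to this mean. So some set $\I$ contains at least
$4\eps'N^2$ pairs of $\B$ and satisfies $\det Q_{\I\I}\ge3^{-N}$. Split it as
$\I_1\sqcup\I_2$, in a way that depends only on $\I$ and $\B$, so that at
least $2\eps'N^2$ of these pairs meet both parts.

The resolvent $R=(H-\mathbf i)^{-1}$ has imaginary part $Q$. For real
symmetric $S$ and $Q'>0$, diagonalizing $Q'^{-1/2}SQ'^{-1/2}$ shows that
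$|\det(S+\mathbf iQ')|\ge\det Q'$. Hence $V=(R_{\I\I})^{-1}$ satisfies
$|\det V|\le3^N$. Its singular values are at least $1$, because $\|R\|\le1$.
Therefore $\det(I+V^*V)\le18^N$, and the same bound holds for every
submatrix of $V$. By Schur's formula, $V-H_{\I\I}$ is a function of the
entries of $H$ outside $\I\times\I$.

\emph{Choice of rows.} Let $z_1,z_2,\dots$ be the rows of $V_{\I_1\I_2}$,
written as columns, and let $M_k=I+\sum_{l<k}z_lz_l^*$. Then
$\det M_k\le18^N$ and $\prod_k(1+z_k^*M_k^{-1}z_k)\le18^N$. At most $\eps'N$
rows can thus have $z_k^*M_k^{-1}z_k>b$. Consequently there is a set $\I_0$
of rows, carrying at least $\eps'N^2$ pairs of $\B$, such that
\begin{equation}\label{eq:row}
\det M_k\le18^N\quad\text{and}\quad z_k^*M_k^{-1}z_k\le b
\qquad(k\in\I_0).
\end{equation}

\emph{Union bound.} Fix now $\I$ and $\I_0$. Let $\J_k$ be the set of
positions in row $k$ which correspond to pairs of $\B$, and let $j=|\J_k|$.
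Condition on the entries of $H$ outside the block $\I_1\times\I_2$ and its
transpose, on the previous rows, and on the entries of row $k$ outside
$\J_k$. Suppose that $\det M_k\le18^N$.

The second condition in \eqref{eq:row} confines the remaining entries to a
translate of the ellipsoid
$\{\xi\in\R^j:\xi^T(\operatorname{Re}P)\xi\le4b\}$, where
$P=(M_k^{-1})_{\J_k\J_k}$. By concavity of $\log\det$, and then by
interlacing and $M_k^{-1}\le I$,
\[
\det\operatorname{Re}P\ge\det P\ge\det M_k^{-1}\ge18^{-N}.
\]
The conditional probability is therefore at most
\[
18^{N/2}\,\frac{(\pi N)^{j/2}}{\Gamma(j/2+1)}\,(2\rho\sqrt b)^{j}
\le18^{N/2}e^{\pi N}(2\rho\sqrt b)^j\le e^{5N}(2\rho\sqrt b)^j.
\]
Multiply over $k\in\I_0$ and sum over $\I$ and $\I_0$. If $2\rho\sqrt b\le1$,
we get the bound $4^Ne^{5N^2}(2\rho\sqrt b)^{\eps'N^2}$. This is at most
$e^{-AN^2}$ for an explicit $\rho$.
\end{proof}

\subsection{End of the proof}
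Let $\gamma=\eps/(3t)$, and let $(u,v)$ minimize
\[
\Psi(\Sigma^{Lu,Lv})-(1-\gamma)nL(\bar u+\bar v)
\]
over $[-t,t]^{2n}$. If $X$ is symmetric, convexity allows us to take $u=v$.
Comparison with the point $u\equiv t$, $v\equiv0$ gives \eqref{eq:sc2}.

By Lemma~\ref{lem:psi}(i), whenever $u_i>-t$, the quantity
\begin{equation}\label{eq:diag}
\bigl[(I+\Sigma^{Lu,Lv}(\Sigma^{Lu,Lv})^T)^{-1}\bigr]_{ii}
=e^{-2Lu_i}\bigl[(e^{-2L\diag u}+\Sigma e^{2L\diag v}\Sigma^T)^{-1}\bigr]_{ii}
\end{equation}
is at least $\gamma$. Put $u'=\lfloor Lu\rfloor/L$ and
$v'=\lfloor Lv\rfloor/L$. When $(u,v)$ is replaced by $(u',v')$, the
prefactor on the right of \eqref{eq:diag} does not decrease, and the new
matrix to be inverted is at most $e^2$ times the old one. So
\eqref{eq:diag} remains at least $e^{-2}\gamma$. The same holds for the
columns $j$ with $v_j>-t$.

Suppose that \eqref{eq:sc1} fails and that $L\ge4/\eps$. Then the set
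$\B=\{(i,j):u_i'+v_j'>w_{ij}+\eps/2\}$ has more than $\eps n^2$ elements. For
$(i,j)\in\B$, we have $u_i>-t$, $v_j>-t$ and $w_{ij}<2t$.

Fix one of the $(2Lt+1)^{2n}$ values of $(u',v')$; this determines $\B$. The
entries of $B=\Sigma^{Lu',Lv'}$ indexed by $\B$ have densities bounded by
$De^{-\eps L/2}\sqrt n$. Take
$H=\left(\begin{smallmatrix}0&B\\B^T&0\end{smallmatrix}\right)$ in the
independent case, and $H=B$ in the symmetric case. When $L$ exceeds a
computable threshold, Lemma~\ref{lem:ball} applies with parameters $\eps/4$,
$\gamma/8$ and $A+1$. Hence \eqref{eq:sc1} fails with probability at most
$(2Lt+1)^{2n}e^{-(A+1)n^2}$, which is at most $e^{-An^2}$ for large $n$. \qed

\section{Proof of Theorem~\ref{th:main} (linear spectral statistics)}
\label{sec:main}

Fix a machine $\M$ and its game. In this section and in the Appendix, $C$
denotes a constant \emph{computable from the game}, and $C_T$ a constant
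computable from the game and a parameter $T$. These constants may change
from line to line. They never depend on the dimension of a strategy, or on
whether $\M$ halts.

\subsection{The game as an inequality for singular values}
Put
\[
\delta=\frac1{16m^{10}},\qquad\eta=\frac\delta{64K^2},\qquad
\zeta=\frac{\delta\eta^2}4,
\]
and
\[
G_0(\xi)=\dist\bigl(\xi,\{-1,K-1\}\bigr)+\xi-\frac\delta2,\qquad
G(s)=G_0\Bigl(\frac{s-1}\eta\Bigr).
\]
The function $G_0$ is nondecreasing, $2$-Lipschitz and bounded below by $-2$.

The first lemma is a stability version of the equality case in Hoffman's
bound for the chromatic number \cite{Ho}. Games were encoded by graphs in a
related way in \cite{MRV}.

\begin{lemma}\label{lem:hoffman}
Assume that $\M$ does not halt. Let $a_1,\dots,a_d\in\{1,\dots,m\}$. Let $S$
be a real symmetric $d\times d$ matrix with $S_{kl}=0$ unless $a_k$ and $a_l$
are compatible. Then
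$\sum_k\dist(\lambda_k(S),\{-1,K-1\})\ge\delta d$.
\end{lemma}

Its proof is given in Appendix~\ref{app:hoffman}. We now encode
compatibility by differences of integers. Let
\begin{gather*}
\W^0=\{4^b-4^a:1\le a,b\le m\},\qquad
\W^+=\{4^b-4^a:a<b,\ a\text{ and }b\text{ compatible}\},\\
\W=\W^0\cup\{\ell\in\mathbb Z:4\cdot4^m\le|\ell|\le6\cdot4^m\}.
\end{gather*}
A relation $\sum_ac_a4^a=0$ with integers $|c_a|\le3$ is trivial. In
particular, a nonzero element of $\W^0$ determines $(a,b)$.

\begin{lemma}\label{lem:core}
Assume that $\M$ does not halt. Let $Z$ be a real matrix whose rows and
columns carry integer labels $\alpha_i$ and $\beta_j$, with
$\beta_j-\alpha_i\in\W$ for all $i,j$. Suppose that $Z=Z^0+Z^+$, where $Z^0$
is supported on $\{\beta_j=\alpha_i\}$ and $Z^+$ on
$\{\beta_j-\alpha_i\in\W^+\}$. Then, for every $d$,
\[
\sum_{k\le d}\Bigl[\frac12\bigl(s_k(Z^0)-1\bigr)^2+\zeta G(s_k(Z))\Bigr]\ge0.
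\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of labels carried both by a row and by a column,
so that $\mathcal C-\mathcal C\subset\W$. We first construct a map
$a:\mathcal C\to\{1,\dots,m\}$ such that
\begin{equation}\label{eq:hom}
\alpha'-\alpha\in\W^+\quad\Longrightarrow\quad
a(\alpha)\text{ and }a(\alpha')\text{ are compatible}.
\end{equation}
The elements of $\W^0$ have modulus less than $4^m$, and the other elements
of $\W$ have modulus at least $4^{m+1}$. So $\alpha'-\alpha\in\W^0$ is an
equivalence relation on $\mathcal C$, and it suffices to treat one class.

Fix $\alpha_0$ in the class, and write its other elements as
$\alpha_0+4^b-4^a$ with $a\ne b$. The difference of two such elements lies in
$\W^0$, so their pairs $(a,b)$ and $(a',b')$ satisfy $a=a'$ or $b=b'$. It
follows that all the pairs have the same first coordinate, or all have the
same second coordinate. The class is thus contained in a translate of
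$\{4^a:a\le m\}$ or of $\{-4^a:a\le m\}$. This defines $a(\cdot)$, and
\eqref{eq:hom} holds.

Let $\sigma_k=s_k(Z^0)$. The terms with $\sigma_k=0$ are at least
$\frac12-2\zeta\ge0$, so we may assume that $d\le\operatorname{rank}Z^0$.
The matrix $Z^0$ is block diagonal. We can therefore choose its $k$th left
and right singular vectors $e_k,e_k'$ supported on rows and columns with a
common label in $\mathcal C$. Let $a_k$ be the image of this label under
$a(\cdot)$. By \eqref{eq:hom}, the matrix $B=(e_k^TZe_l')_{k,l\le d}$
satisfies
\[
\tfrac12(B+B^T)=I+\diag(\sigma_k-1)+\eta S,
\]
with $S$ as in Lemma~\ref{lem:hoffman}. Since $\tr S=0$, that lemma gives
$\tr G_0(S)\ge\delta d/2$. Moreover,
$s_k(Z)\ge s_k(B)\ge\lambda_k((B+B^T)/2)$. By the monotonicity of $G_0$ and
Lidskii's inequality,
\[
\sum_{k\le d}G(s_k(Z))
\ge\sum_{k\le d}\Bigl(\frac\delta2-\frac2\eta|\sigma_k-1|\Bigr)
\ge-\frac2{\delta\eta^2}\sum_{k\le d}(\sigma_k-1)^2.
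\]
It remains to multiply by $\zeta$.
\end{proof}

The matrices which violate this inequality when $\M$ halts are built from
the following one.

\begin{lemma}\label{lem:E0}
Let $U$ be the $K\times K$ matrix with ones strictly above the diagonal and
zeros elsewhere, and let $E_0=I+2\eta U$. The singular values of $E_0$ lie in
$[3/4,2]$, their product is $1$, and
$\sum_{k\le K}G(s_k(E_0))\le-K\delta/4$.
\end{lemma}

\begin{proof}
The first two assertions are clear. The matrix $U+U^T$ has trace zero and
eigenvalues in $\{-1,K-1\}$. Hence $S=I+\eta(U+U^T)$ satisfies
$\tr G(S)=-K\delta/2$. The matrix
$E_0^TE_0-S^2=\eta^2(4U^TU-(U+U^T)^2)$ has norm at most $4K^2\eta^2$, so
$|s_k(E_0)-\lambda_k(S)|\le8K^2\eta^2$. Each term of the sum therefore
changes by at most $16K^2\eta=\delta/4$.
\end{proof}

\subsection{The mixture components and the statistic}
We use integer parameters $T$, $1/r$, $1/\eps$ and $L$, each large with
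respect to the game and to the previous ones. Put
\[
w_0=7\cdot4^m,\qquad t=2w_0,\qquad\varrho=\frac r{2T^3},\qquad
\theta=\frac{\varrho\zeta\delta}{8T},\qquad c_*=w_0+\frac\varrho T+\theta.
\]
Let $\mathcal Y=T^{-3}\mathbb Z\cap[-1,1]$. A \emph{letter} is a pair
$(\ell,y)\in\W\times\mathcal Y$ such that $y=0$ unless
$\ell\in\{0\}\cup\W^+$. Each letter will index a component of $\nu$. Its
\emph{exponent} $w$ and its \emph{cost} $c$ are
\[
w=w_0+\ell\in[2,t],\qquad c=w+\frac r{2T}\,y^2\,\mathbf 1_{\{\ell=0\}}.
\]
A \emph{type} is a letter or one of two further symbols, which will stand for
the other components of $\nu$. These are \emph{coarse}, with $(w,c)=(0,1)$,
and \emph{fine}, with $(w,c)=(2t,2t+1)$. An $n\times n$ array of types
defines arrays $(w_{ij})$ and $(c_{ij})$.

For $s\ge1/2$, let
\[
h(s)=-w_0+\frac1T\Bigl(\zeta G(s)-\log s-\frac12\Bigr).
\]
Let $g(s)$ be $0$ on $[0,\frac12]$, $(4s-2)h(s)$ on $[\frac12,\frac34]$, and
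$h(s)$ on $[\frac34,\infty)$. Since $h\le0$ on $[\frac12,\frac34]$, we have
$g\ge h$ on $[\frac12,\infty)$. Since $G$ grows linearly, $h\ge-C$. Moreover,
$g$ is $C$-Lipschitz. For $\Sigma=X/\sqrt n$, consider the linear spectral
statistic
\[
\F(\Sigma)=\frac1{nL}\Psi(e^{Lt}\Sigma)-t
+\frac1n\sum_{k\le n}g\bigl(s_k(\sqrt r\,\Sigma)\bigr).
\]

The next two propositions hold when $T$, $1/r$, $1/\eps$ and $L$ exceed
successive thresholds. Their proofs show that each threshold is computable
from the game and the previous parameters.

\begin{prop}\label{prop:no}
Assume that $\M$ does not halt. Consider an array of types and a matrix $X$
with $|X_{ij}|\le4$, such that $|X_{ij}-y_{ij}|\le e^{-L}$ whenever the type
of $(i,j)$ is a letter $(\ell_{ij},y_{ij})$. If some $u,v\in[-t,t]^n$ satisfy
\eqref{eq:sc1} and \eqref{eq:sc2}, then $\bar c+\F(\Sigma)\ge-\theta$.
\end{prop}

\begin{prop}\label{prop:yes}
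Assume that $\M$ halts. For large $n$, there is a symmetric array of letters
$(\ell_{ij},y_{ij})$ with the following properties: $\bar c\le c_*$; the
matrix $Y=(y_{ij}/\sqrt n)$ has norm at most $Cr^{-1/2}$; and
$\F(\Sigma)\le-c_*-2\theta$ whenever $|X_{ij}-y_{ij}|\le e^{-Lw_{ij}}$ for all
$i,j$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:no}}
We may assume that $\bar c+\F(\Sigma)\le0$, that $\eps\le r\le1/4$, and that
$e^{-L}\le r$. Let $Z=\sqrt r\,\Sigma$ and $d=\#\{k:s_k(Z)\ge1/2\}$. Since
$\|Z\|_2^2\le16rn$, we have $d\le64rn$. Put $\Delta_{ij}=w_{ij}-u_i-v_j$. By
\eqref{eq:sc1}, the average of the negative part of $\Delta$ is at most
$C\eps$. Hence \eqref{eq:sc2} gives
\begin{equation}\label{eq:start}
\bar c+\F(\Sigma)\ge(\bar c-\bar w)+\overline{|\Delta|}
+\frac1{nL}\Psi(\Sigma^{Lu,Lv})+\frac1n\sum_{k\le d}h(s_k(Z))-C\eps.
\end{equation}
The first three terms on the right are nonnegative, and the fourth is at
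least $-Cr$. Therefore
\begin{equation}\label{eq:small}
(\bar c-\bar w)+\overline{|\Delta|}\le Cr.
\end{equation}
In particular, all but $Crn^2$ of the types are letters.

\subsubsection*{Labels for rows and columns}
The integer $w_{ij}-w_{ij_0}-w_{i_0j}+w_{i_0j_0}$ does not change when $w$ is
replaced by $\Delta$. By \eqref{eq:small}, there is thus a pair $(i_0,j_0)$
for which it vanishes for all but $Crn^2$ pairs $(i,j)$. Set
\[
\alpha_i=w_{i_0j_0}-w_{ij_0},\qquad\beta_j=w_{i_0j}-w_0.
\]
These labels are integers in $[-2t,2t]$. Call $(i,j)$ \emph{regular} if its
type is a letter and $\ell_{ij}=\beta_j-\alpha_i$. All but $Crn^2$ pairs are
regular.

Call a row \emph{heavy} if at least $r^{1/3}n$ rows carry its label, and
define heavy columns likewise. All but $Cr^{1/3}n$ rows and columns are
heavy. If $i$ and $j$ are heavy, at least $r^{2/3}n^2$ pairs carry the labels
$(\alpha_i,\beta_j)$. For small $r$ one of them is regular, and so
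$\beta_j-\alpha_i\in\W$.

Let $\hat Z_{ij}=\sqrt{r/n}\,y_{ij}$ if $(i,j)$ is regular and $i,j$ are
heavy, and let $\hat Z_{ij}=0$ otherwise. Split
$\hat Z=\hat Z^0+\hat Z^+$ according to whether $\ell_{ij}=0$ or
$\ell_{ij}\in\W^+$. Lemma~\ref{lem:core} applies to $\hat Z$, restricted to
the heavy rows and columns. Moreover,
\begin{equation}\label{eq:hat}
\|Z-\hat Z\|_2\le Cr^{1/6}\sqrt{rn},\qquad
\|\hat Z\|_2\le\sqrt{rn},\qquad
\bar c-\bar w\ge\frac1{2Tn}\|\hat Z^0\|_2^2.
\end{equation}

\subsubsection*{Reversing the scaling}
Let $Z(\tau)=(e^{\tau(u_i+v_j-w_0)}Z_{ij})$ and $\pi(\tau)=\Pi_d(Z(\tau))$.
Then $\Sigma^{Lu,Lv}=r^{-1/2}e^{Lw_0}Z(L)$. By Lemma~\ref{lem:psi}(iv),
\[
\Psi(\Sigma^{Lu,Lv})\ge Lw_0d+d\log r^{-1/2}+\pi(0)
+\frac LT\bigl(\pi(0)-\pi(-T)\bigr).
\]
Since $r^{-1/2}s_k(Z)\ge1$ for $k\le d$, we deduce that
\begin{equation}\label{eq:convex}
\frac1L\Psi(\Sigma^{Lu,Lv})\ge w_0d
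+\frac1T\sum_{k\le d}\bigl[\log s_k(Z)-\log s_k(Z(-T))\bigr].
\end{equation}

On the support of $\hat Z$, we have $u_i+v_j-w_0=\ell_{ij}-\Delta_{ij}$ and
\[
|e^{-T(\ell_{ij}-\Delta_{ij})}-e^{-T\ell_{ij}}|^2\le C_T|\Delta_{ij}|.
\]
On the support of $\hat Z^+$, we have $\ell_{ij}\ge1$. All the scaling
factors in $Z(-T)$ are at most $C_T$. Hence \eqref{eq:small} and
\eqref{eq:hat} yield
\begin{equation}\label{eq:reverse}
\|Z(-T)-\hat Z^0\|_2\le\bigl(e^{-T}+C_Tr^{1/6}\bigr)\sqrt{rn}.
\end{equation}

\subsubsection*{Conclusion}
Insert \eqref{eq:hat} and \eqref{eq:convex} into \eqref{eq:start}. The terms
$w_0$ and $\log s_k(Z)$ cancel with those of $h$. With $-\log s\ge1-s$, we
obtain
\[
Tn\bigl(\bar c+\F(\Sigma)\bigr)\ge\frac12\|\hat Z^0\|_2^2
+\sum_{k\le d}\Bigl[\frac12-s_k(Z(-T))+\zeta G(s_k(Z))\Bigr]-CTn\eps.
\]
Now replace $Z(-T)$ by $\hat Z^0$, and $Z$ by $\hat Z$. By Mirsky's
inequality, \eqref{eq:hat}, \eqref{eq:reverse} and $d\le64rn$, the error is
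at most $(Ce^{-T}+C_Tr^{1/6})rn$. After this replacement, the first two terms
have a nonnegative sum by Lemma~\ref{lem:core}. Thus
\[
\bar c+\F(\Sigma)\ge-\frac rT\bigl(Ce^{-T}+C_Tr^{1/6}\bigr)-C\eps.
\]
Since $\theta=r\zeta\delta/(16T^4)$, it suffices to take $T$ large, then $r$
small, then $\eps$ small. \qed

\subsection{Proof of Proposition~\ref{prop:yes}}
Let $(P_a)$ be the projective strategy of Proposition~\ref{prop:mip}, and let
$d_0$ be its dimension. Put $k_0=T^3/r$, and let $d$ be the largest multiple
of $2Kd_0$ such that $2k_0d\le n$. Then $n-2k_0d$ is bounded and
$d/n\to\varrho$.

Replace $P_a$ by $P_a\otimes I$, acting on $\R^{d/K}$. Its rank $d_a$ is
even, and either vanishes or tends to infinity. List orthonormal bases of the
ranges of $P_1,\dots,P_m$ one after the other. This gives vectors
$e_1,\dots,e_d$, with $e_k$ in the basis of $P_{a_k}$. Define
\[
E_{kl}=(E_0)_{x(a_k)x(a_l)}\,\langle e_k,e_l\rangle.
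\]
The vectors attached to one question form an orthonormal basis of
$\R^{d/K}$, so $E$ is orthogonally conjugate to $E_0\otimes I_{d/K}$.
Partition $E$ into blocks $E^{ab}$ according to the values of $a_k$ and
$a_l$. Then $E^{aa}=I$. For $a\ne b$, we have $E^{ab}=0$ unless
$4^b-4^a\in\W^+$.

The next lemma, proved in Appendix~\ref{app:flat}, moves the entries of $E$
onto the grid $\mathcal Y$.

\begin{lemma}\label{lem:flat}
Let $\xi=\sqrt{n/r}/k_0$. For large $n$, there are block diagonal orthogonal
matrices $O,O'$ and a $d\times d$ matrix $\hat E$ with the following
properties. The entries of $\xi\hat E$ belong to $\mathcal Y$; the matrix
$\hat E$ vanishes on each block on which $E$ vanishes; and
\[
\|\hat E\|\le C,\qquad\|\hat E-OEO'\|_2^2\le CdT^{-3}.
\]
\end{lemma}

Index $2k_0d$ of the $n$ coordinates by triples $i=(k,s,\pm)$ with $k\le d$
and $s\le k_0$, and put $z_i=\pm(3\cdot4^m-4^{a_k})$. For the remaining
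coordinates, put $z_i=3\cdot4^m-4$. Let $\ell_{ij}=z_i+z_j\in\W$. For
$i=(k,s,+)$ and $j=(l,s',-)$, we have $\ell_{ij}=4^{a_l}-4^{a_k}$, and we set
$y_{ij}=y_{ji}=\xi\hat E_{kl}$. All other $y_{ij}$ are zero.

This is a symmetric array of letters. The nonzero singular values of
$\sqrt r\,Y$ are those of $\hat E$, each counted twice. In particular,
$\|Y\|\le Cr^{-1/2}$.

\subsubsection*{The cost}
We have $\bar w=w_0+o(1)$. The diagonal blocks of $OEO'$ are orthogonal, so
\[
\bar c-\bar w=\frac1{Tn}\sum_a\|\hat E^{aa}\|_2^2
\le\frac\varrho T\bigl(1+CT^{-3/2}\bigr).
\]
Hence $\bar c\le c_*$ when $T$ and then $n$ are large.

\subsubsection*{The mutual information}
Put $u_i=z_i+w_0/2$, so that $w_{ij}=u_i+u_j$. Since $t-w_{ij}\ge0$,
Lemma~\ref{lem:psi}(ii) gives
\[
\Psi(e^{Lt}\Sigma)\le nL(t-\bar w)+\Psi(\Sigma^{Lu,Lu}).
\]
The entries of $(\Sigma-Y)^{Lu,Lu}$ are bounded by $n^{-1/2}$. So
Lemma~\ref{lem:psi}(iii) gives
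$\Psi(\Sigma^{Lu,Lu})\le\Psi(Y^{Lu,Lu})+2n$. We now apply
Lemma~\ref{lem:psi}(ii) to a $d\times d$ matrix:
\[
\Psi(Y^{Lu,Lu})
=2\Psi\Bigl(\bigl(e^{L(w_0+4^{a_l}-4^{a_k})}r^{-1/2}\hat E_{kl}\bigr)\Bigr)
\le2Lw_0d+\Psi(Y)\le2Lw_0d+n.
\]
Altogether,
\begin{equation}\label{eq:mi}
\frac1{nL}\Psi(e^{Lt}\Sigma)-t\le-w_0+2w_0\varrho+\frac3L+o(1).
\end{equation}

\subsubsection*{The remaining term}
By Lemma~\ref{lem:E0},
\[
\frac1d\sum_{k\le d}g(s_k(E))\le-w_0-\frac1{2T}-\frac{\zeta\delta}{4T}.
\]
The function $g$ is $C$-Lipschitz and $g(0)=0$. Mirsky's inequality and
Lemma~\ref{lem:flat} therefore give
\[
\frac1n\sum_{k\le n}g\bigl(s_k(\sqrt r\,\Sigma)\bigr)
\le-2w_0\varrho-\frac\varrho T-4\theta+C\varrho T^{-3/2}+Ce^{-L}+o(1).
\]
Adding \eqref{eq:mi}, we find
$\F(\Sigma)\le-c_*-3\theta+C\varrho T^{-3/2}+C/L+o(1)$. This is at most
$-c_*-2\theta$ when $T$, then $L$, then $n$ are large. \qed

\subsection{The law of the entries}
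Enumerate the Turing machines as $\M_1,\M_2,\dots$. We choose their
parameters recursively, and write the index only when it is needed.

For $\M_q$, first fix $T,r,\eps$ as required by Propositions~\ref{prop:no}
and~\ref{prop:yes}. Let $N_0$ be the number of types. Choose an integer
$\Lambda$ such that
\begin{equation}\label{eq:Lambda}
\Lambda\theta\ge2+\log N_0,\qquad
N_0e^{-\Lambda}\le2^{-q}\min\Bigl(10^{-2},\
\min_{q'<q}e^{-2t_{q'}\Lambda_{q'}}\Bigr).
\end{equation}
Let $D$ be a positive integer which is at least $e^{L_{q'}t_{q'}}$ for all
$q'<q$. Compute an integer $C_0\ge t-\inf g$, so that $\F\ge-C_0$ whatever
$L$ is. Put $A=\Lambda C_0$. Finally, choose $L$ large enough for both
propositions and for Theorem~\ref{th:scaling} with parameters
$(t,D,A,\eps)$.

Write $\mathcal U(y,b)$ for the uniform law on $[y-b,y+b]$, and define
\[
\nu_q=\sum_{\text{letters }(\ell,y)}e^{-\Lambda(c-1)}\,\mathcal U(y,e^{-Lw}),
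\qquad
\nu=\pi_1\mathcal U(0,1)+\pi_2\mathcal U(0,2)+\pi_3\mathcal U(0,4)
+\sum_{q\ge1}\nu_q.
\]
The measure $\sum_q\nu_q$ is symmetric and supported in $[-2,2]$. By
\eqref{eq:Lambda}, its moments satisfy $\mu_0\le10^{-2}$, $\mu_2\le4\mu_0$ and
$\mu_4\le16\mu_0$. The moments of $\nu$ of order $0,2,4$ are $1,1,3$ if
\[
180\pi_3=4-4\mu_0+15\mu_2-5\mu_4,\qquad
3\pi_2=2+\mu_0-3\mu_2-15\pi_3,\qquad
\pi_1=1-\mu_0-\pi_2-\pi_3.
\]
These three weights are positive. All the choices above are effective, and
$\nu_q$ has mass at most $2^{-q}$. Hence $\nu$ is computable.

\subsection{End of the proof}\label{sec:end}
Fix $\M=\M_q$. Put $J=\Lambda(c_*-1)$ and
\[
f(\lambda)=\Lambda\Bigl(\frac1{2L}\log(1+e^{2Lt}\lambda)-t
+g(\sqrt{r\lambda})+c_*+2\theta\Bigr)-1,
\]
so that
$n^{-1}\tr f(\Sigma_n\Sigma_n^T)=\Lambda(\F(\Sigma_n)+c_*+2\theta)-1$.

Sample each independent entry by first drawing a component of the mixture
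$\nu$. The type of the entry is the corresponding letter if the component
belongs to $\nu_q$. It is fine if the component belongs to some $\nu_{q'}$
with $q'>q$, and coarse otherwise.

By \eqref{eq:Lambda}, a type of cost $c$ has probability at most
$e^{-\Lambda(c-1)}$, with equality for letters. An array of types (symmetric
in the Wigner model) therefore has probability at most
\begin{equation}\label{eq:prob}
\exp\bigl(-\omega n^2\Lambda(\bar c-1)+O(n)\bigr),
\end{equation}
with equality for arrays of letters. Conditionally on the types, $X_n$
satisfies the assumptions of Theorem~\ref{th:scaling}.

\emph{Suppose that $\M$ does not halt.} By Theorem~\ref{th:scaling} and
Proposition~\ref{prop:no}, for large $n$ and uniformly over the types,
\[
\E\bigl[e^{-\omega n^2\Lambda(\bar c+\F(\Sigma_n))}\bigm|\text{types}\bigr]
\le e^{\omega n^2\Lambda\theta}+e^{-An^2}e^{\omega n^2\Lambda C_0}
\le2e^{\omega n^2\Lambda\theta}.
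\]
There are at most $N_0^{\omega n^2+n}$ arrays. By \eqref{eq:prob} and
\eqref{eq:Lambda},
\begin{equation}\label{eq:fno}
\limsup_nF_n(f)\le\log N_0-J-\Lambda\theta+1\le-J-1.
\end{equation}

\emph{Suppose that $\M$ halts.} The array of Proposition~\ref{prop:yes} has
probability at least $\exp(-\omega n^2J+O(n))$. Given this array,
$n^{-1}\tr f(\Sigma_n\Sigma_n^T)\le-1$. Moreover, the variables
$X_{ij}-y_{ij}$ are then centered, bounded by $1$, and independent (up to
symmetry in the Wigner model). So $\|\Sigma_n-Y\|$ is bounded by an absolute
constant with conditional probability at least $1/2$ \cite[Section 4.4]{Ve}.
We can thus compute an integer $b$, of the form $C/r$, such that
\begin{equation}\label{eq:fyes}
\PP\bigl(n^{-1}\tr f(\Sigma_n\Sigma_n^T)\le-1,\ \|\Sigma_n\|^2\le b\bigr)
\ge\exp\bigl(-\omega n^2J+O(n)\bigr).
\end{equation}

It remains to replace $f$ by a polynomial. The function $f$ is computable and
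continuous, and $|f(\lambda)|$ is at most a computable multiple of
$1+\sqrt\lambda$. Compute $p_0\in\mathbb Q[\lambda]$ with
$f\le p_0\le f+\frac12$ on $[0,2b]$. Then compute $k$ so large that
$p(\lambda)=p_0(\lambda)+\frac12(\lambda/b)^k$ dominates $f$ on
$[2b,\infty)$. We have $p\ge f$ on $\R_+$ and $p\le f+1$ on $[0,b]$. Thus
\eqref{eq:fno} gives \eqref{eq:no}, and \eqref{eq:fyes} gives \eqref{eq:yes}.
The construction of $(p,J)$ does not use whether $\M$ halts.
Theorem~\ref{th:main} is proved. \qed

\section{Proof of Theorem~\ref{th:rate} (rate function)}\label{sec:rate}

Suppose that an LDP holds along a subsequence, with a lower semicomputable
rate function $\mathcal R=\sup_k\mathcal R_k$. We may assume that
$\mathcal R_k$ increases with $k$. Given $\M$, let $f$ and $J$ be as in
Section~\ref{sec:end}.

Since $f(\lambda)=O(1+\sqrt\lambda)$, the map $\mu\mapsto\int f\,d\mu$ is
continuous on $\mathcal K$, with a computable modulus of continuity. By
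Varadhan's lemma \cite[Theorem 4.3.1]{DZ}, $-F_n(f)$ converges along the
subsequence to
\[
J_\infty=\min_{\mu\in\mathcal K}\Bigl(\mathcal R(\mu)+\int f\,d\mu\Bigr).
\]
By \eqref{eq:fyes} and \eqref{eq:fno}, we have $J_\infty\le J$ if $\M$ halts,
and $J_\infty\ge J+1$ otherwise.

Let $J_k$ be the same minimum with $\mathcal R_k$ in place of $\mathcal R$.
It can be computed to any accuracy, using finite nets of $\mathcal K$. By
compactness, $J_k$ increases to $J_\infty$. Hence $\M$ does not halt if and
only if $J_k>J+\frac12$ for some $k$. The machines which do not halt would
then form a recursively enumerable set, which is false. \qed

\appendix
\section{Remaining proofs}

\subsection{Proof of Lemma~\ref{lem:hoffman}}\label{app:hoffman}
Suppose that the sum is less than $\delta d$. Then there is an orthogonal
projection $\Pi$ such that
\[
K\Pi=I+S+R,\qquad\|R\|_1\le\delta d.
\]
Let $d'$ be its rank. Taking traces gives $|Kd'-d|\le\delta d$. So $d'\ge1$
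and $\|R\|_1\le2K\delta d'$.

Let $D_a$ be the coordinate projection on $\{k:a_k=a\}$, and let
$D^x=\sum_{x(a)=x}D_a$. On the range of $\Pi$, define $A_a=K\Pi D_a\Pi$ and
$A^x=K\Pi D^x\Pi$. Then $0\le A_a\le KI$ and $\sum_xA^x=KI$.

For a conflict $\{a,b\}$, we have $D_a(I+S)D_b=0$. Hence
\begin{equation}\label{eq:conf}
\tr A_aA_b=K\tr(\Pi D_aRD_b)\le2K^2\delta d'.
\end{equation}
Similarly, $D^xSD^x=0$ gives $\tr(A^x)^2=\tr A^x+K\tr(RD^x\Pi D^x)$. Summing
over $x$, we get
\[
\sum_x\|A^x-I\|_2^2=K\tr\Bigl(R\sum_xD^x\Pi D^x\Bigr)\le2K^2\delta d'.
\]

We now correct $(A_a)$ into a strategy. Let $B^x=\max(A^x,1)^{-1/2}$, in the
sense of functional calculus. The matrices $B^xA_aB^x$ with $x(a)=x$ sum to
$\min(A^x,1)$. Adding $(I-A^x)_+$ to one of them, for each $x$, defines a
strategy $(A_a')$ of dimension $d'$. Since
$\|B^x-I\|_2\le\frac12\|A^x-I\|_2$, we have
\[
\|A_a'-A_a\|_2\le(K+1)\|A^{x(a)}-I\|_2\le(K+1)K\sqrt{2\delta d'}.
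\]
Moreover, $\|A_a\|_2\le K\sqrt{d'}$ and $\|A'_b\|_2\le\sqrt{d'}$. With
\eqref{eq:conf} and $2\le K\le m$, every conflict satisfies
\[
\tr A_a'A_b'\le\bigl(2K^2\delta+(K+1)^2K\sqrt{2\delta}\bigr)d'
\le\bigl(2m^2\delta+3.2\,m^3\sqrt\delta\bigr)d'.
\]
There are at most $m^2/2$ conflicts. Their total is therefore at most
$(m^{-6}/16+0.4)d'<d'/2$, which contradicts Proposition~\ref{prop:mip}. \qed

\subsection{Proof of Lemma~\ref{lem:flat}}\label{app:flat}
For large $n$, we have $2dT^{-3}\le\xi^2\le3dT^{-3}$. Let the blocks
$O_a,O_a'$ of $O,O'$ be independent and Haar distributed on $SO(d_a)$, and
put $E'=OEO'$.

Consider a block $(a,b)$, and suppose for instance that $0<d_a\le d_b$. Each
entry of $E'$ in this block has the law of $\langle e,E^{ab}e'\rangle$, where
$e,e'$ are independent uniform unit vectors. Since
$\|E^{ab}\|_2^2\le4d_a$, its fourth moment is at most
$9\|E^{ab}\|_2^4/(d_ad_b)^2\le144/d_b^2$. Consequently,
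$\sum_{k,l}\E(E'_{kl})^4\le144m^2$.

Let $\chi$ be the projection of $\R$ onto $[-1,1]$, and let
$E''=\xi^{-1}\chi(\xi E')$, entrywise. Since $|s-\chi(s)|^2\le s^4$,
\[
\E\|E''-E'\|_2^2\le144m^2\xi^2\le CdT^{-3}.
\]

We next bound the operator norm of the block $(a,b)$ of $E''$. Fix $O_a$ and
two unit vectors $e,e'$. The function
\[
O_b'\longmapsto\xi^{-1}\bigl\langle e,\chi(\xi O_aE^{ab}O_b')\,e'\bigr\rangle
\]
is $2$-Lipschitz for the Hilbert--Schmidt norm. It is odd, and
$-I\in SO(d_b)$ because $d_b$ is even, so it has mean zero. By concentration
on $SO(d_b)$ \cite[Theorem 5.17]{Me}, it exceeds $s$ with probability at most
$e^{-d_bs^2/C}$. A union bound over two $\frac14$-nets, of size at most
$9^{d_b}$ each, shows that the block has norm at most $C$ with probability
tending to one. When $d_a>d_b$, exchange the roles of $O_a$ and $O_b'$.

By Markov's inequality, we can therefore fix $O,O'$ such that $\|E''\|\le C$
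and $\|E''-E'\|_2^2\le CdT^{-3}$.

Finally, round the entries of $\xi E''$ to neighboring points of
$\mathcal Y$, independently and without bias, and call the result
$\xi\hat E$. Zero entries remain zero. The rounding errors are independent,
centered and bounded by $T^{-3}$. Hence
$\|\hat E-E''\|_2^2\le d^2T^{-6}/\xi^2\le dT^{-3}$. With positive
probability, we also have $\|\hat E-E''\|\le CT^{-3}\sqrt d/\xi\le C$
\cite[Section 4.4]{Ve}. \qed

\begin{thebibliography}{99}\small

\bibitem{BS} Z.~D. Bai and J.~W. Silverstein. CLT for linear spectral
statistics of large-dimensional sample covariance matrices.
\emph{Ann. Probab.} 32 (2004).

\bibitem{Ba} F. Barthe. On a reverse form of the Brascamp--Lieb inequality.
\emph{Invent. Math.} 134 (1998).

\bibitem{BG} G. Ben Arous and A. Guionnet. Large deviations for Wigner's law
and Voiculescu's non-commutative entropy.
\emph{Probab. Theory Related Fields} 108 (1997).

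\bibitem{Bh} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.

\bibitem{BC} C. Bordenave and P. Caputo. A large deviation principle for
Wigner matrices without Gaussian tails. \emph{Ann. Probab.} 42 (2014).

\bibitem{BCV} L. Bowen, M. Chapman and T. Vidick. The Aldous--Lyons
conjecture II: Undecidability. arXiv:2501.00173.

\bibitem{CV} S. Chatterjee and S.~R.~S. Varadhan. Large deviations for random
matrices. \emph{Commun. Stoch. Anal.} 6 (2012).

\bibitem{DZ} A. Dembo and O. Zeitouni. \emph{Large Deviations Techniques and
Applications}, 2nd ed. Springer, 1998.

\bibitem{Formal} \emph{Formal large deviation principle for sub-Gaussian
Wigner matrices}. Preprint, arXiv:2612.48245.

\bibitem{Fo} J. Forster. A linear lower bound on the unbounded error
probabilistic communication complexity. \emph{J. Comput. System Sci.} 65
(2002).

\bibitem{Gr} B. Groux. Asymptotic freeness for rectangular random matrices
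and large deviations for sample covariance matrices with sub-Gaussian tails.
\emph{Electron. J. Probab.} 22 (2017).

\bibitem{Gui} A. Guionnet. Rare events in random matrix theory.
\emph{Proc. Int. Cong. Math. 2022}, Vol.~2, 1008--1052.

\bibitem{GH} A. Guionnet and J. Husson. Large deviations for the largest
eigenvalue of Rademacher matrices. \emph{Ann. Probab.} 48 (2020).

\bibitem{GZ} A. Guionnet and O. Zeitouni. Concentration of the spectral
measure for large matrices. \emph{Electron. Commun. Probab.} 5 (2000).

\bibitem{HP} F. Hiai and D. Petz. Eigenvalue density of the Wishart matrix
and large deviations. \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.}
1 (1998).

\bibitem{Ho} A.~J. Hoffman. On eigenvalues and colorings of graphs. In
\emph{Graph Theory and its Applications}. Academic Press, 1970.

\bibitem{Je} D. Jekel. On counterexamples to the unification of free entropy.
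arXiv:2610.27243.

\bibitem{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen.
$\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383.

\bibitem{LS} B. Landon and P. Sosoe. Almost-optimal bulk regularity
conditions in the CLT for Wigner matrices. arXiv:2204.03419.

\bibitem{Ly} R. Lyons. Determinantal probability measures.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 98 (2003).

\bibitem{LP} A. Lytova and L. Pastur. Central limit theorem for linear
eigenvalue statistics of random matrices with independent entries.
\emph{Ann. Probab.} 37 (2009).

\bibitem{MRV} L. Man\v cinska, D.~E. Roberson and A. Varvitsiotis. Deciding
the existence of perfect entangled strategies for nonlocal games.
arXiv:1506.07429.

\bibitem{MP} V.~A. Mar\v cenko and L.~A. Pastur. Distribution of eigenvalues
for some sets of random matrices. \emph{Mat. Sb.} 72 (1967).

\bibitem{Me} E. Meckes. \emph{The Random Matrix Theory of the Classical
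Compact Groups}. Cambridge Univ. Press, 2019.

\bibitem{Na} J. Najim. Large deviations for the trace of a Wigner matrix to
the power $k$. Open problem session, YEP workshop, Eurandom, 2006.

\bibitem{NY} J. Najim and J. Yao. Gaussian fluctuations for linear spectral
statistics of large random covariance matrices. \emph{Ann. Appl. Probab.} 26
(2016), 1837--1887.

\bibitem{OAI} OpenAI. A finite-entropy separation of microstates and
nonmicrostates free entropy. Preprint, 2026.

\bibitem{Sh} M. Shcherbina. Central limit theorem for linear eigenvalue
statistics of the Wigner and sample covariance random matrices.
arXiv:1101.3249.

\bibitem{Ve} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge
Univ. Press, 2018.

\end{thebibliography}
\end{document}
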